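\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
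\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[Roughness of Furstenberg measure in higher rank]{Roughness of Furstenberg measure for finitely supported random walks on lattices in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a lattice in $\PSL_2(\R)^r$, or more generally in $\SO_0(d+1,1)\times\PSL_2(\R)^k$. We prove that the Furstenberg measure of a finitely supported, Zariski-dense random walk on $\Gamma$ never has a density in a Sobolev space of positive order. In particular it never has a H\"older density. The theorem holds in every rank and includes the irreducible cocompact lattices. For non-uniform lattices in arbitrary semisimple groups we rule out continuous densities.
\end{abstract}

\maketitle

\section{Introduction}

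Let $G$ be a connected semisimple Lie group with finite center and no compact factors, and let $P$ be a minimal parabolic subgroup. We call a probability measure $\mu$ on $G$ \emph{Zariski-dense} if its support generates a Zariski-dense subgroup. Such a measure has a unique stationary measure $\nu$ on $G/P$, its \emph{Furstenberg measure}; see \cite{BQbook}. Write $m_K$ for the probability measure on $G/P$ invariant under a maximal compact subgroup $K$.

There are two known ways to make $\nu$ smooth. One is to allow infinite support: by Furstenberg's discretization of Brownian motion \cite{Fur}, lattices carry measures with $\nu=m_K$. The other is to allow dense subgroups: B\'ar\'any--Pollicott--Simon \cite{BPS} found finitely supported measures with $\nu\ll m_K$, and Bourgain \cite{Bou} and Benoist--Quint \cite{BQ} obtained densities with any prescribed finite number of derivatives. The Singularity Conjecture of Kaimanovich--Le Prince \cite{KlP}, in its form for discrete groups, concerns the case where neither is allowed.

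\begin{conjecture}\label{conj}
If a Zariski-dense measure $\mu$ has finite support contained in a discrete subgroup of $G$, then $\nu$ is singular with respect to $m_K$.
\end{conjecture}

For $G=\PSL_2(\R)$, the work of Guivarc'h--Le Jan \cite{GlJ} on non-uniform lattices was recently completed by B\'enard \cite{Ben} and Kosenko--Tiozzo \cite{KT}, who treated cocompact ones. Bogachev \cite{Bog} extended this to cocompact real hyperbolic lattices with a convex cocompact codimension-one subgroup. In higher rank, Lee--Tiozzo--van Limbeek \cite{LTvL} and Kim--Zimmer \cite{KZ} proved singularity for subgroups of infinite covolume when $G$ has Property (T). Their theorems hold without finiteness of the support, so by Furstenberg's examples their arguments cannot apply to lattices.

In this paper we find an obstruction that distinguishes finite from infinite support on higher rank lattices.

\begin{theorem}\label{thm:main}
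Let $G=\SO_0(d+1,1)\times\PSL_2(\R)^k$, where $d\ge1$ and $k\ge0$, and let $\Gamma<G$ be a lattice. Let $\mu$ be a finitely supported, Zariski-dense probability measure on $\Gamma$.

Then there is no $s>0$ for which $\nu$ has a density in the Sobolev space $H^s(G/P)$.
\end{theorem}

For $d=1$ the group is $\PSL_2(\R)^r$ with $r=k+1$, the boundary is a torus, and the theorem says that
\[
\sum_{q\in\Z^r}|q|^{\varepsilon}\,|\widehat\nu(q)|^2=\infty\qquad\text{for every }\varepsilon>0 .
\]
The irreducible lattices covered include $\PSL_2(\mathcal O_F)$ for every number field $F\ne\mathbb Q$ with at most one complex place, and the cocompact quaternionic analogues of these groups.

The smooth densities of \cite{Bou,BQ} come from a spectral gap. The theorem shows that this mechanism is unavailable on our lattices, whatever the finite support and the weights.

\begin{corollary}\label{cor}
In the setting of Theorem \ref{thm:main}, $\nu$ has no H\"older continuous density. Moreover, if $f_n$ is the density of $\mu^{*n}*m_K$, then $\|f_{n+1}-f_n\|_{L^2}$ does not decay exponentially.
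\end{corollary}

For non-uniform lattices, a short separate argument works in every $G$. It applies for instance to $\SL_n(\Z)$.

\begin{theorem}\label{thm:cusp}
Let $\Gamma$ be a non-uniform lattice in a connected semisimple Lie group with finite center and no compact factors. Then the Furstenberg measure of a finitely supported, Zariski-dense probability measure on $\Gamma$ has no continuous density.
\end{theorem}

\begin{remark}\mbox{}
\begin{enumerate}
\item These results fall short of Conjecture \ref{conj}: they do not exclude an absolutely continuous $\nu$ with a rougher density. They also do not cover cocompact lattices in simple groups of higher rank.
\item We do not assume that $\mu$ is symmetric, or that its support generates $\Gamma$.
\item The proof of Theorem \ref{thm:main} starts from an idea of \cite{KT,Bog}. A walk with bounded steps must visit any thick wall that it crosses, and a wall imposes too few linear conditions to determine a function on the boundary. The use of von Neumann dimension to make this count is due to Bogachev. In those papers the wall is preserved by a subgroup of $\Gamma$, and the boundary data are square-integrable functions.

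Our wall is a hyperplane in the first factor times all the other factors. We place it at random, and count by mass transport \cite{BLPS}. The main difficulty is to make the count in the $k$ extra factors. The usual Bergman spaces have positive dimension (see \cite{GHJ}), but they are invariant under the wrong action, and their elements are too singular on the boundary. The main new ingredient, in Section \ref{sec:space}, is a space of positive dimension whose elements are distributions of \emph{arbitrarily small} order, and on which the linear conditions are equivariant. It is built from a holomorphic contraction of the disc.
\end{enumerate}
\end{remark}

\section{Preliminaries}\label{sec:prelim}

Until Section \ref{sec:cusp}, $G=G_0\times G_1\times\dots\times G_k$. Here $G_0=\SO_0(d+1,1)$ acts on the unit ball of $\R^{d+1}$ with center $o$, and each other factor $G_i=\PSU(1,1)$ acts on the disc $\D$. All hyperbolic metrics have curvature $-1$. We write $g=(g_0,g')=(g_0,g_1,\dots,g_k)$. The Furstenberg boundary is $S^d\times\T^k$. If $m_0$ is the round probability measure on $S^d$, then $g_0m_0$ has density $\Pi(g_0o,\cdot)$, where
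\[
\Pi(p,\xi)=\Big(\frac{1-|p|^2}{|p-\xi|^2}\Big)^{d},\qquad e^{-\dist(o,p)}\le 1-|p|^2\le 4e^{-\dist(o,p)} .
\]

For $t\in\R$ put $\cW^t=L^2(S^d;H^t(\T^k))$, with norm
\[
\|\varphi\|_t^2=\sum_{q\in\Z^k}(1+|q|)^{2t}\,\|\widehat\varphi(\cdot,q)\|^2_{L^2(S^d)} .
\]
For $s>0$ we have $H^s(G/P)\subseteq\cW^s$. We regard elements of $\cW^{-s}$ as generalized functions, and elements of $\cW^s$ as densities of measures. The resulting actions of $G$ are strongly continuous representations by bounded operators. The bilinear pairing satisfies $\langle\varphi\circ g,f\rangle=\langle\varphi,gf\rangle$.

We use two standard results.

\begin{theorem}[see Gou\"ezel \cite{Gou}]\label{thm:escape}
Let $\gamma_1,\gamma_2,\dots$ be independent elements of $G_0$ with a common finitely supported, Zariski-dense law. There is $\kappa>0$ such that, for all large $n$,
\[
\mathbb P\big(\dist(o,\gamma_1\cdots\gamma_no)\le\kappa n\big)\le e^{-\kappa n}.
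\]
\end{theorem}

\begin{theorem}[Howe--Moore \cite{HM}]\label{thm:mixing}
If $\Gamma<G$ is an irreducible lattice and $\alpha_1,\alpha_2\in L^2(G/\Gamma)$, then
\[
\int\alpha_1(g^{-1}z)\alpha_2(z)\,dz\longrightarrow\frac{1}{\vol(G/\Gamma)}\int\alpha_1\int\alpha_2\qquad\text{as }g\to\infty .
\]
\end{theorem}

Let $h(\xi)$ denote the last coordinate of $\xi\in\R^{d+1}$, and set
\[
U=\{\xi\in S^d:h(\xi)>0\},\qquad O=\{\eta\in S^d:h(\eta)<-1/2\}.
\]
The next lemma is a form of the injectivity lemma of \cite{Bog}. We include a short proof.

\begin{lemma}\label{lem:inj}
If $\psi\in L^1(U)$ and $\int_U\psi(\xi)|\eta-\xi|^{-2d}\,dm_0(\xi)=0$ for all $\eta\in O$, then $\psi=0$.
\end{lemma}

\begin{proof}
Project stereographically from the south pole. After multiplication by a positive smooth function, $\psi$ becomes an integrable function $\psi_1$ on the unit ball of $\R^d$. It satisfies $\int\psi_1(y)|x-y|^{-2d}dy=0$ for all large $|x|$. Since
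\[
\Delta_x|x-y|^{-2a}=2a(2a+2-d)|x-y|^{-2a-2},
\]
the same holds with exponent $-2d-2j$ for every integer $j\ge0$. By the Weierstrass theorem, it then holds with any continuous function of $|x-y|$ as kernel. So the real-analytic function $\psi_1*e^{-|\cdot|^2}$ vanishes for large $|x|$, hence everywhere. Taking Fourier transforms gives $\psi_1=0$.
\end{proof}

Finally, we need equivariant holomorphic maps of the disc that contract strongly.

\begin{lemma}\label{lem:contract}
For every $\delta>0$ there are a torsion-free cocompact lattice $\Lambda<\PSU(1,1)$, a homomorphism $\rho:\Lambda\to\PSU(1,1)$ and a nonconstant holomorphic map $F:\D\to\D$ such that $F\circ\lambda=\rho(\lambda)\circ F$ for all $\lambda\in\Lambda$, and $F$ is $\delta$-Lipschitz for the hyperbolic metric.
\end{lemma}

\begin{proof}
Fix a closed hyperbolic surface $\Sigma$ and a finite $1/j$-dense set $B_j\subset\Sigma$. Uniformize the orbifold with underlying Riemann surface $\Sigma$ and cone points of order two at $B_j$. This gives a cocompact Fuchsian group $\Lambda_j$ and a holomorphic quotient map $\D\to\Lambda_j\backslash\D=\Sigma$, which is critical at every preimage of $B_j$. Lift it to a map $F_j$ into the universal cover $\D$ of $\Sigma$. Then $F_j$ is equivariant for a homomorphism $\Lambda_j\to\pi_1(\Sigma)$, and it is critical at every preimage of a $1/j$-dense subset of $\D$.

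Suppose that no $F_j$ is $\delta$-Lipschitz. After composing with isometries on both sides, we have $F_j(0)=0$ and $|F_j'(0)|>\delta$. A subsequence converges locally uniformly to a map with nonzero derivative at $0$. For large $j$ in this subsequence, $F_j$ is therefore injective on a fixed disc, and the image of that disc contains another fixed disc. The second disc eventually meets the $1/j$-dense set, so $F_j$ has a critical point in the first. This is a contradiction.

Take a $\delta$-Lipschitz $F_j$ and a torsion-free subgroup of finite index in $\Lambda_j$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Assume that $\nu$ has a density $f\in H^s(G/P)$, with $s>0$. We first reduce to irreducible $\Gamma$. There is a product of simple factors of $G$ in which the projection of $\Gamma$ is an irreducible lattice. This product is again of the form in Theorem \ref{thm:main}, because $\PSL_2(\R)\simeq\SO_0(2,1)$. The image of $\mu$ is Zariski-dense, and its Furstenberg measure is a marginal of $\nu$, which has an $H^s$ density. So we assume from now on that $\Gamma$ is irreducible.

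Let $\beta(g)$ be the signed distance from $g_0o$ to the hyperplane $\{h=0\}$, positive on the side of $U$. Put $\ell=1+\max_{\gamma\in\supp\mu}\dist(o,\gamma_0o)$, and define the \emph{wall}
\[
W=\{g\in G:|\beta(g)|\le\ell\}.
\]
We say that $\varphi\in\cW^{-s}$ is \emph{carried by} a set $A\subseteq S^d$ if $\varphi(\xi,\cdot)=0$ for almost every $\xi\notin A$. For $\varphi\in\cW^{-s}$ define
\[
u_\varphi(g)=\langle\varphi,g\nu\rangle .
\]
By stationarity, $u_\varphi(g)=\sum_\gamma\mu(\gamma)u_\varphi(g\gamma)$. We prove three propositions, which together are contradictory.

\begin{proposition}\label{prop:exist}
For every $\varepsilon\in(0,s]$ there are $x\in G$ and a nonzero $\varphi\in\cW^{-\varepsilon}$, carried by $U$, such that $u_\varphi=0$ on $x\Gamma\cap W$.
\end{proposition}

\begin{proposition}\label{prop:stop}
There is $\varepsilon\in(0,s]$ with the following property. If $x\in G$, if $\varphi\in\cW^{-\varepsilon}$ is carried by $U$, and if $u_\varphi=0$ on $x\Gamma\cap W$, then $u_\varphi=0$ on $x\Gamma\cap\{\beta<0\}$.
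\end{proposition}

\begin{proposition}\label{prop:unique}
If $x\in G$, if $\varphi\in\cW^{-s}$ is carried by $U$, and if $u_\varphi=0$ on $x\Gamma\cap\{\beta<0\}$, then $\varphi=0$.
\end{proposition}

\subsection{A space of distributions of small order}\label{sec:space}

Fix $\varepsilon\in(0,s]$, and choose $\delta>0$ with $k\delta\le\varepsilon$. Let $\Lambda,\rho,F$ be given by Lemma \ref{lem:contract}, and let $\cF_1$ be a bounded fundamental domain for $\Lambda$ in $\D$. Write $dA$ for Euclidean area. Put
\[
\omega(z)=(1-|z|^2)\,(1-|F(z)|^2)^2,\qquad dv=(1-|z|^2)^{-2}dA .
\]
Let $\cD$ be the closed subspace of holomorphic functions in $L^2(\D,\omega\,dv)$.

\begin{lemma}\label{lem:D}
The space $\cD$ contains the constants. There is $c>0$ such that every $\varphi=\sum a_qz^q$ in $\cD$ satisfies
\[
\|\varphi\|_{\cD}^2\ge c\sum_{q\geq 0}(1+q)^{-2\delta}|a_q|^2 .
\]
\end{lemma}

\begin{proof}
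The hyperbolic derivative $\theta=|F'|(1-|z|^2)/(1-|F|^2)$ is continuous, $\Lambda$-invariant and not identically zero. If $F=\sum b_qz^q$, then
\[
\int_\D\theta^2\omega\,dv=\int_\D|F'|^2(1-|z|^2)\,dA=\pi\sum_{q\ge1}\frac{q}{q+1}|b_q|^2\le\pi .
\]
The function $\log\omega$ is Lipschitz for the hyperbolic metric. Hence
\[
\int_{\lambda\cF_1}\omega\,dv\le C\int_{\lambda\cF_1}\theta^2\omega\,dv
\]
with $C$ independent of $\lambda\in\Lambda$. Summing over $\lambda$ shows that $1\in\cD$.

Since $F$ is $\delta$-Lipschitz, $1-|F(z)|^2\ge c(1-|z|^2)^\delta$. Thus $\omega\,dv\ge c^2(1-|z|^2)^{2\delta-1}dA$. The monomials are orthogonal for the last measure, and the squared norm of $z^q$ is comparable to $(1+q)^{-2\delta}$.
\end{proof}

The subgroup $\SO_0(d,1)<G_0$ preserves $\beta$, the hemisphere $U$, and the measure $h^{-d}dm_0$ on $U$. It acts on $U$ as on the hemisphere model of hyperbolic $d$-space. Choose a torsion-free cocompact lattice $\Lambda_0$ in it \cite{Bor}, and put
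\[
L=\Lambda_0\times\Lambda^k<G,\qquad Z=U\times\D^k .
\]
Give $Z$ the product of the measures $h^{-d}dm_0$ and $\omega\,dv$. The group $L$ acts freely and properly on $Z$, with a fundamental domain $\cF=\cF_0\times\cF_1^k$. Define
\[
\cH=L^2(U,h^{-d}dm_0)\otimes\cD^{\otimes k}\subseteq L^2(Z).
\]

By Lemma \ref{lem:D} and the inequality $h^{-d}\ge1$, taking boundary values on $\T^k$ and extending by zero outside $U$ gives a bounded injection $\cH\to\cW^{-\varepsilon}$. We identify $\varphi\in\cH$ with its image. This is compatible with composition by elements of $L$, since a holomorphic function is the Poisson integral of its boundary values.

Let $P_\cH$ and $P_\cD$ be the orthogonal projections onto $\cH$ and $\cD$, and regard indicator functions as multiplication operators. Then
\begin{equation}\label{eq:infinite}
\tr(\one_\cF P_\cH\one_\cF)=\dim L^2(\cF_0)\cdot\tr(\one_{\cF_1}P_\cD\one_{\cF_1})^k=\infty,
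\end{equation}
because $1\in\cD$ makes the last trace positive.

Next we define an action of $L$. For $g\in\PSU(1,1)$ write $gz=(az+b)/(\bar bz+\bar a)$ with $|a|^2-|b|^2=1$, and put $j(g,z)=\bar bz+\bar a$. This is defined up to sign, and $1-|gz|^2=(1-|z|^2)/|j(g,z)|^2$. For $\lambda\in L$ set
\[
J_\lambda(z)=\prod_{i=1}^kj(\lambda_i,z_i)\,j\big(\rho(\lambda_i),F(z_i)\big)^2,\qquad V_\lambda\varphi=\frac{\varphi\circ\lambda}{J_\lambda}.
\]
We have $\prod_i\omega(\lambda_iz_i)=|J_\lambda(z)|^{-2}\prod_i\omega(z_i)$, and $dv$ is invariant. So $V_\lambda$ is unitary on $L^2(Z)$. It preserves $\cH$, and $V_\lambda\one_\cF V_\lambda^{-1}=\one_{\lambda^{-1}\cF}$. The sign ambiguity plays no role, since we only conjugate by $V_\lambda$.

The operator $V_\lambda$ is not composition with $\lambda$, but a finite-dimensional space of multipliers absorbs the difference. Let $\cP$ be the span of the functions
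\[
\prod_{i=1}^kz_i^{a_i}F(z_i)^{b_i},\qquad 0\le a_i\le1,\quad0\le b_i\le2 .
\]
These are bounded and holomorphic, so they act boundedly on $\cH$. We have $1\in\cP$ and $\dim\cP\le6^k$. By the equivariance of $F$, the map $p\mapsto J_\lambda\cdot(p\circ\lambda)$ is a linear automorphism of $\cP$.

For $g\in G$ let $Q(g)$ be the orthogonal projection of $L^2(Z)$ onto the orthogonal complement, in $\cH$, of
\[
\{\varphi\in\cH:\langle p\varphi,g\nu\rangle=0\text{ for all }p\in\cP\}.
\]
The functionals here are bounded on $\cH$, because $g\nu\in\cW^s\subseteq\cW^\varepsilon$. So $Q(g)$ has rank at most $6^k$, and it depends measurably on $g$. The identity
\[
\langle p\varphi,\lambda g\nu\rangle=\big\langle (p\varphi)\circ\lambda,\,g\nu\big\rangle=\big\langle J_\lambda\,(p\circ\lambda)\,V_\lambda\varphi,\;g\nu\big\rangle
\]
shows that
\begin{equation}\label{eq:equiv}
Q(\lambda g)=V_\lambda^{-1}Q(g)V_\lambda\qquad(\lambda\in L,\ g\in G).
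\end{equation}

\subsection{Vanishing on a wall}

\begin{proof}[Proof of Proposition \ref{prop:exist}]
We view a point $Y\in G/\Gamma$ as a discrete subset of $G$, and write $dY$ for the invariant probability measure on $G/\Gamma$. The wall $W$ is invariant under left multiplication by $L$, with compact quotient. Let $\mathcal E\subset W$ be a bounded Borel fundamental domain. Then
\[
I:=\int\#(Y\cap\mathcal E)\,dY=\frac{\vol(\mathcal E)}{\vol(G/\Gamma)}<\infty .
\]

Suppose that $T(Y,g)$, for $g\in Y\cap W$, is a measurable family of positive operators on $L^2(Z)$ with $T(\lambda Y,\lambda g)=V_\lambda^{-1}T(Y,g)V_\lambda$. We claim that
\begin{equation}\label{eq:mtp}
\int\sum_{g\in Y\cap W}\tr\big(\one_\cF T(Y,g)\one_\cF\big)\,dY=\int\sum_{g\in Y\cap\mathcal E}\tr T(Y,g)\,dY .
\end{equation}
To see this, split $W$ into the sets $\lambda\mathcal E$. In the term belonging to $\lambda$, replace $(Y,g)$ by $(\lambda Y,\lambda g)$. That term becomes
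\[
\int\sum_{g\in Y\cap\mathcal E}\tr\big(\one_{\lambda^{-1}\cF}T(Y,g)\one_{\lambda^{-1}\cF}\big)\,dY .
\]
Summing over $\lambda$ gives \eqref{eq:mtp}.

By \eqref{eq:equiv} we may take $T(Y,g)=Q(g)$, and then the right side of \eqref{eq:mtp} is at most $6^kI$. So for almost every $Y$, the sum $\sum_{g\in Y\cap W}\tr(\one_{\lambda\cF}Q(g)\one_{\lambda\cF})$ is finite for $\lambda=e$, and hence by equivariance for all $\lambda\in L$. For such $Y$ the quadratic form
\[
\mathfrak q_Y(\varphi)=\sum_{g\in Y\cap W}\|Q(g)\varphi\|^2
\]
is finite on each $L^2(\lambda\cF)$, so it is densely defined. It is closed by Fatou's lemma. Let $S_Y$ be the associated nonnegative self-adjoint operator. Its kernel is the orthogonal complement of the closed span $\mathcal K_Y\subseteq\cH$ of the ranges of the $Q(g)$, $g\in Y\cap W$.

For $t>0$ put $R_Y=(S_Y+t)^{-1/2}$. This is measurable in $Y$, by monotone convergence of forms, and it is equivariant. The range of $R_Y$ is the form domain, and
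\[
\sum_{g\in Y\cap W}R_YQ(g)R_Y=S_Y(S_Y+t)^{-1}\le1 .
\]
Each summand is positive, of norm at most $1$ and rank at most $6^k$, so its trace is at most $6^k$. Applying \eqref{eq:mtp} to these summands gives
\[
\int\tr\big(\one_\cF\,S_Y(S_Y+t)^{-1}\one_\cF\big)\,dY\le6^kI .
\]
As $t$ decreases to $0$, the operator $S_Y(S_Y+t)^{-1}$ increases to the projection $P_Y$ onto $\mathcal K_Y$. Thus $\tr(\one_\cF P_Y\one_\cF)<\infty$ for almost every $Y$, and \eqref{eq:infinite} implies $\mathcal K_Y\ne\cH$.

Fix such a $Y=x\Gamma$, and take a nonzero $\varphi\in\cH$ orthogonal to $\mathcal K_Y$. Since $1\in\cP$, we have $\langle\varphi,g\nu\rangle=0$ for every $g\in x\Gamma\cap W$.
\end{proof}

\subsection{Vanishing on a half-space}

For $y\in G$ let $w_n=y\gamma^{(1)}\cdots\gamma^{(n)}$ be the $\mu$-random walk started at $y$. By stationarity $\E[w_n\nu]=y\nu$. In this subsection the constants $C$ may depend on $y$ and $\varphi$, but the exponents depend only on $\mu$ and $s$.

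\begin{lemma}\label{lem:mass}
There is $c>0$ such that $\E\big[\one_{\{\beta(w_n)<0\}}\,w_n\nu(U\times\T^k)\big]\le Ce^{-cn}$.
\end{lemma}

\begin{proof}
Since $f\in L^2$, the Cauchy--Schwarz inequality gives
\[
g\nu(A\times\T^k)\le\|f\|_{L^2}\,(g_0m_0(A))^{1/2}
\]
for all $g\in G$ and Borel sets $A\subseteq S^d$. Split $U$ into $\{0<h<\eta\}$ and $\{h\ge\eta\}$, where $\eta=e^{-\kappa n/4}$ and $\kappa$ comes from Theorem \ref{thm:escape}. The first part contributes at most
\[
y\nu(\{0<h<\eta\}\times\T^k)\le C\eta^{1/2}.
\]

For the second part let $p=(w_n)_0o$. If $\beta(w_n)<0$, then $|p-\xi|\ge\eta$ whenever $h(\xi)\ge\eta$. The formula for $\Pi$ then gives
\[
(w_n)_0m_0\{h\ge\eta\}\le\min\big(1,(4e^{-\dist(o,p)}\eta^{-2})^d\big)\le4e^{-\dist(o,p)}\eta^{-2}.
\]
Outside an event of probability at most $Ce^{-\kappa n}$, this is at most $Ce^{-\kappa n/2}$. So $c=\kappa/8$ works.
\end{proof}

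\begin{proof}[Proof of Proposition \ref{prop:stop}]
Let $\varphi$ be as in the statement, with $\varepsilon\le s/2$ to be chosen. Let $y\in x\Gamma$ satisfy $\beta(y)<-\ell$, and let $\tau$ be the first time that $\beta(w_n)\ge-\ell$. A step changes $\beta$ by less than $\ell$, so $w_\tau\in x\Gamma\cap W$ whenever $\tau<\infty$. Applying optional stopping at the bounded time $\min(\tau,n)$, we get
\[
u_\varphi(y)=\langle\varphi,\sigma_n\rangle,\qquad\text{where }\sigma_n=\E\big[\one_{\{\tau>n\}}\,w_n\nu\big].
\]

We need two bounds on $\sigma_n$. First, each element of $\supp\mu$ acts boundedly on $\cW^s$, so there is $M>0$ with
\[
\|\sigma_n\|_s\le Ce^{Mn}.
\]
Second, $0\le\sigma_n\le y\nu$. By the Sobolev embedding theorem, $f\in L^p$ for some $p>2$. So the densities of the $\sigma_n$ are bounded in $L^p$. By Lemma \ref{lem:mass}, their $L^1$ norms on $U\times\T^k$ are at most $Ce^{-cn}$. H\"older's inequality gives $c_1>0$ with
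\[
\|\sigma_n\|_{L^2(U\times\T^k)}\le Ce^{-c_1n}.
\]

Put $b=2(M+1)/s$. Let $\varphi_n$ be obtained from $\varphi$ by keeping the Fourier modes on $\T^k$ with $1+|q|\le e^{bn}$. Then $\varphi_n$ is carried by $U$, and
\[
\|\varphi_n\|_0\le Ce^{\varepsilon bn},\qquad\|\varphi-\varphi_n\|_{-s}\le Ce^{-(s-\varepsilon)bn}\le Ce^{-(M+1)n}.
\]
Therefore
\[
|u_\varphi(y)|\le Ce^{(\varepsilon b-c_1)n}+Ce^{-n}.
\]
Choose $\varepsilon\le s/2$ with $\varepsilon b<c_1$, and let $n\to\infty$. The points with $-\ell\le\beta(y)<0$ lie in $W$, so nothing is left to prove for them.
\end{proof}

\subsection{Non-vanishing on a half-space}

We now pass from the coset $x\Gamma$ to the whole group. The method is thickening and mixing, as in Eskin--McMullen \cite{EM}.

Put $U'=\{\xi\in S^d:h(\xi)>-1/4\}$. For large $t$, let $E_t$ be the set of $g\in G$ such that
\[
|\dist(o,g_0o)-t|<2,\qquad h\Big(\frac{g_0o}{|g_0o|}\Big)<-\frac13,\qquad\dist(0,g_i0)<2\quad(1\le i\le k).
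\]
Define $E_t^\circ$ in the same way, with $1,-\frac12,1$ in place of $2,-\frac13,2$. Both sets are right $K$-invariant and contained in $\{\beta<0\}$.

\begin{lemma}\label{lem:sum}
Fix $x\in G$. There is $C$ such that, for all large $t$, all $\psi\in\cW^{-s}$ carried by $U'$ and all $f_1\in\cW^s$,
\[
\sum_{y\in x\Gamma\cap E_t}|\langle\psi,yf_1\rangle|\le C\,\|\psi\|_{-s}\,\|f_1\|_s .
\]
\end{lemma}

\begin{proof}
For $y\in E_t$ we have $\Pi(y_0o,\cdot)\le Ce^{-dt}$ on $U'$. Also $y'$ stays in a compact set, so it acts on $H^s(\T^k)$ with bounded norm. A change of variables in $S^d$ gives
\begin{equation}\label{eq:piece}
\|\one_{U'}\,yf_1\|_s^2\le Ce^{-dt}\int_{y_0^{-1}U'}\|f_1(\zeta,\cdot)\|^2_{H^s(\T^k)}\,dm_0(\zeta).
\end{equation}

If $y,\tilde y\in x\Gamma$, then $y\tilde y^{-1}$ lies in the discrete group $x\Gamma x^{-1}$. So the sets $By$, $y\in x\Gamma$, are disjoint when $B$ is a small enough neighborhood of $e$. Comparing volumes gives $\#(x\Gamma\cap E_t)\le Ce^{dt}$.

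We claim that the sets $y_0^{-1}U'$, for $y\in x\Gamma\cap E_t$, have bounded overlap. Suppose $y_0\zeta\in U'$. The angle at $o$ between $y_0o$ and $y_0\zeta$ is bounded below, so the ray from $y_0o$ to $y_0\zeta$ passes within bounded distance of $o$. Apply $y_0^{-1}$. We find that $y_0^{-1}o$ is within bounded distance of the point at distance $t$ along the ray from $o$ to $\zeta$. Hence $y^{-1}\in g_{\zeta,t}B_1$, where $g_{\zeta,t}\in G$ does not depend on $y$, and $B_1$ is a fixed compact set. Any two such elements $y,\tilde y$ satisfy $y\tilde y^{-1}\in B_1^{-1}B_1\cap x\Gamma x^{-1}$. This set is finite, which proves the claim.

The lemma now follows from \eqref{eq:piece} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:unique}]
Write $u=u_\varphi$. Let $B$ be a small symmetric neighborhood of $e$, so that $b_0U\subseteq U'$ for $b\in B$, and $BE_t^\circ B\subseteq E_t$ for all large $t$. For $b,\tilde b\in B$ and $y\in x\Gamma\cap E_t$ we have $u(y)=0$. Hence
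\[
u(by\tilde b)=\langle\varphi\circ b-\varphi,\;y\tilde bf\rangle+\langle\varphi,\;y(\tilde bf-f)\rangle .
\]
Lemma \ref{lem:sum} and strong continuity give
\begin{equation}\label{eq:small}
\sum_{y\in x\Gamma\cap E_t}|u(by\tilde b)|\le\epsilon(B),
\end{equation}
where $\epsilon(B)$ does not depend on $t,b,\tilde b$ and tends to $0$ as $B$ shrinks.

Take a continuous $\alpha\ge0$ with compact support in $B$ and integral $1$. Integrate \eqref{eq:small} against $\alpha(b)\alpha(\tilde b)$, and substitute $g=by\tilde b$. If $g\in E_t^\circ$, then $y\in E_t$ automatically. We obtain
\[
\int_{E_t^\circ}|u(g)|\,\Phi(g)\,dg\le\epsilon(B),\qquad\text{where }\Phi(g)=\int_G\alpha(b)\sum_{y\in x\Gamma}\alpha(y^{-1}b^{-1}g)\,db .
\]
By unfolding, $\Phi(g)=\int_{G/\Gamma}\alpha_1(g^{-1}z)\alpha_2(z)\,dz$, where
\[
\alpha_1(a\Gamma)=\sum_{\gamma\in\Gamma}\alpha\big((a\gamma)^{-1}\big),\qquad\alpha_2(a\Gamma)=\sum_{\gamma\in\Gamma}\alpha(a\gamma x^{-1}).
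\]
These functions are bounded and have integral $1$. By Theorem \ref{thm:mixing}, $\Phi\to1/\vol(G/\Gamma)$ uniformly on $E_t^\circ$ as $t\to\infty$. Since $B$ can be taken arbitrarily small, it follows that $\int_{E_t^\circ}|u|\,dg\to0$.

The average of $a\nu$ over $a\in K$ is $m_K$, and $E_t^\circ$ is right $K$-invariant. Therefore
\begin{equation}\label{eq:haar}
\int_{E_t^\circ}|\langle\varphi,gm_K\rangle|\,dg\longrightarrow0 .
\end{equation}
Let $\widetilde\varphi(\xi,z)$, for $z\in\D^k$, be the Poisson integral of $\varphi(\xi,\cdot)$. It is a real-analytic function of $z$ with values in $L^2(U)$, and
\[
\langle\varphi,gm_K\rangle=\int_U\Pi(g_0o,\xi)\,\widetilde\varphi(\xi,g'0)\,dm_0(\xi).
\]
Use polar coordinates $(R,\eta)$ for $p=g_0o$. The volume element is a multiple of $\sinh^dR\,dR\,dm_0(\eta)$. As $R\to\infty$,
\[
\sinh^dR\cdot\Pi(p,\xi)\longrightarrow2^d|\eta-\xi|^{-2d}
\]
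uniformly for $\eta\in O$ and $\xi\in U$. So \eqref{eq:haar} implies that
\[
\int_U\widetilde\varphi(\xi,z)\,|\eta-\xi|^{-2d}\,dm_0(\xi)=0
\]
for almost all, and by continuity all, $\eta\in O$ and $z$ near $0$. Lemma \ref{lem:inj} gives $\widetilde\varphi(\cdot,z)=0$ for $z$ near $0$. By analyticity $\widetilde\varphi=0$, and hence $\varphi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\varepsilon$ from Proposition \ref{prop:stop}. For this $\varepsilon$, take $x$ and $\varphi\ne0$ from Proposition \ref{prop:exist}. Then $u_\varphi$ vanishes on $x\Gamma\cap\{\beta<0\}$, which contradicts Proposition \ref{prop:unique}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A H\"older function of exponent $a$ lies in $H^s$ for $s<a$, which gives the first assertion.

For the second, finite support gives $\|f_n\|_{H^1}\le Ce^{Mn}$ for some $M$. Suppose that $\|f_{n+1}-f_n\|_{L^2}\le Ce^{-cn}$ with $c>0$. By interpolation,
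\[
\|f_{n+1}-f_n\|_{H^s}\le Ce^{(sM-(1-s)c)n},
\]
which is summable for small $s>0$. The limit of the $f_n$ is then a stationary probability density in $H^s$, contrary to Theorem \ref{thm:main}.
\end{proof}

\section{Non-uniform lattices}\label{sec:cusp}

\begin{proof}[Proof of Theorem \ref{thm:cusp}]
We may assume that $G$ has trivial center. Since $\Gamma$ is non-uniform, there is a proper parabolic subgroup $P_1$ whose unipotent radical $N$ meets $\Gamma$ in a lattice of $N$. For an irreducible factor of rank one this is due to Garland--Raghunathan \cite{GR}. In higher rank it follows from arithmeticity \cite{Mar}.

Fix a $K$-invariant inner product on $\mathfrak g$, and let $v\in\bigwedge^{\dim N}\mathfrak g$ be a unit vector representing the Lie algebra $\mathfrak n$ of $N$. We claim that
\[
\inf_{\gamma\in\Gamma}\|\gamma v\|>0 .
\]
Indeed, $\log(\Gamma\cap N)$ contains a lattice $\mathcal L$ of $\mathfrak n$ \cite[Chapter II]{Rag}. The covolume of $\mathrm{Ad}(\gamma)\mathcal L$ in its span is proportional to $\|\gamma v\|$. If the infimum were zero, Minkowski's theorem would give nontrivial elements of $\Gamma$ tending to $e$.

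Suppose that $\nu$ has a continuous density. Then its image $\nu_1$ on $G/P_1$ has a continuous density $f_1$ with respect to the $K$-invariant probability measure. The value of the density of $\gamma\nu_1$ at the base point $\xi_1=eP_1$ is
\[
H(\gamma)=\frac{f_1(\gamma^{-1}\xi_1)}{\|\gamma^{-1}v\|}.
\]
By the claim, $H$ is bounded on $\Gamma$. The stationarity equation is a finite sum of continuous functions, so it holds at every point. Evaluating it at $\xi_1$ shows that $H$ is $\mu$-harmonic.

Let $w_n$ be the walk started at $\gamma\in\Gamma$. We use the law of large numbers for the Iwasawa cocycle, which holds at every flag, together with the fact that the Lyapunov vector lies in the open Weyl chamber \cite[Chapter 10]{BQbook}. Applied to the reflected measure, they show that $\|w_n^{-1}v\|\to\infty$ almost surely. By bounded convergence,
\[
H(\gamma)=\lim_{n\to\infty}\E[H(w_n)]=0 .
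\]
So $f_1$ vanishes on $\Gamma\xi_1$. Lattices act minimally on $G/P_1$ \cite{Mos}, and hence $f_1=0$. This is impossible for the density of a probability measure.
\end{proof}

\end{document}
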